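# Uniqueness in law for the stochastic heat equation with degenerate noise, and the spatial limit of interactive neutral reproduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak existence and uniqueness in law for $\partial_tu=\frac12\partial_x^2u+b(x,u)+\sigma(u)\dot W$ on the line under a local, one-sided condition on $\sigma$. Where $\sigma$ is positive it needs no modulus of continuity and may jump. At the edge of its support it may vanish like any power. For $b=0$ and coefficients with power-law zeros we obtain a dichotomy of Engelbert–Schmidt type, with critical exponent $3/4$. In particular, nonnegative solutions with noise $u^\gamma\dot W$ are unique in law for $\gamma<1/2$, which answers a question of Burdzy, Mueller and Perkins. We also identify the scaling limit of spatial Moran models with interactive neutral reproduction, whether or not they have a moment dual.

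## 1. Introduction

Baake, Cordero and Dopmeyer [2] study a Moran model in which a neutral reproduction event may require a "checking" individual to be fit. Its diffusion limit has variance $z(1-z)\Gamma(z)$ with $\Gamma(z)=r+\kappa(1-z)$. They derive its moment dual genealogically, as a step towards understanding models with interactions.

A principal use of such duals is to characterise spatial models. But duality is fragile. If two checking individuals must be fit, then $\Gamma(z)=r+\kappa(1-z)^2$. The generator now maps $z^n$ to a polynomial containing $-\kappa\binom n2z^{n+2}$, so no Markov chain is a moment dual. To treat general interactions one needs a uniqueness theory, independent of duality, for

$$\partial_tu=\tfrac12\partial_x^2u+b(x,u)+\sigma(u)\dot W,\qquad t\ge0,\ x\in\mathbb R,\tag{1.1}$$

where $\dot W$ is space-time white noise. This paper provides one.

### 1.1 Results

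Solutions are weak solutions with continuous paths in $C_{\rm tem}$, the space of continuous $f$ with $\sup_x|f(x)|e^{-\lambda|x|}<\infty$ for every $\lambda>0$. Our hypotheses, for some $L<\infty$, are as follows.

**(B)** $b$ is continuous, $|b(x,z)|\le L(1+|z|)$, and $z\mapsto b(x,z)-Lz$ is nonincreasing.

**(S0)** $\sigma:\mathbb R\to[0,\infty)$ is lower semicontinuous, has at most countably many discontinuities, and satisfies $\sigma(z)\le L(1+|z|)$.

**(S1)** For every $z_0\in\mathbb R$ and $\vartheta>1$ there are an open interval $O\ni z_0$ and $\gamma>3/4$ such that

$$\sigma(z)\le\vartheta\,\sigma(z')+|z-z'|^\gamma\tag{1.2}$$

holds either for all $z\le z'$ in $O$, or for all $z\ge z'$ in $O$.

**Theorem 1.** *Assume (B), (S0) and (S1). For every $u_0\in C_{\rm tem}$, equation (1.1) has a solution, and its law is unique.*

*Suppose also that $u_0$ takes values in a closed interval $I$, and that at each finite endpoint of $I$, $\sigma$ vanishes and $b$ does not point outwards. Then the solution takes values in $I$.*

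**Theorem 2.** *Assume (S0) and $b=0$. Suppose $\sigma(z_0)=0$ and $\sigma(z)\ge c|z-z_0|^\gamma$ near $z_0$, for some $c>0$ and $0<\gamma<3/4$. Then uniqueness in law fails for $u_0\equiv z_0$.*

A constant in front of $|z-z'|^\gamma$ in (1.2) can be absorbed by lowering $\gamma$ and shrinking $O$. Hence (S1) holds at $z_0$ in each of the following cases.

* **(a)** $\sigma$ has positive one-sided limits at $z_0$, and $\sigma(z_0)$ is the smaller of them.
* **(b)** Near $z_0$ we have $\sigma=g\cdot(m+h)$, where $g$ is positive and continuous, $m$ is monotone, and $h$ is Hölder continuous of order greater than $3/4$.

Say that a zero $z_0$ of $\sigma$ has *exponents* $\gamma_\pm\in(0,\infty]$ if $\sigma(z)\sim c_\pm|z-z_0|^{\gamma_\pm}$ as $z\to z_0\pm$, with $c_\pm>0$. The exponent $\infty$ means that $\sigma$ vanishes near $z_0$ on that side.

**Corollary 3 (dichotomy).** *Let $b=0$. Let $\sigma\ge0$ be continuous with linear growth, and suppose each of its zeros has exponents.*

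1. *If $\max(\gamma_+,\gamma_-)>3/4$ at every zero, uniqueness in law holds for all initial data.*
2. *If $\max(\gamma_+,\gamma_-)<3/4$ at some zero, it fails for some initial data.*

Part 1 follows from (a) and (b), taking for $h$ the side with the larger exponent. Part 2 is Theorem 2. For the SDE $dX=\sigma(X)\,dB$, the Engelbert–Schmidt theorem [6] gives the corresponding criterion $\max(\gamma_+,\gamma_-)\ge1/2$.

**Corollary 4.** *Weak existence and uniqueness in law hold in the following cases.*

1. *Equation (1.1) under (B), for every continuous $\sigma>0$ of linear growth. Jumps as in (a) are also allowed.*
2. *Nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+\psi(x)+u^\gamma\dot W$, for every $\gamma\in(0,1]$ and bounded continuous $\psi\ge0$. The same holds with $1_{\{u>0\}}$ in place of $u^\gamma$.*
3. *$[0,1]$-valued solutions with $\sigma(z)^2=z(1-z)\Gamma(z)$ and a Lipschitz drift $b(z)$ with $b(0)\ge0\ge b(1)$. Here $\Gamma$ is either positive and continuous on $[0,1]$, or a polynomial that is nonnegative there.*

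For parts 2 and 3, extend $\sigma$ by zero and $b$ by its boundary values, and use (a) and (b). In Section 8 we prove that the equation in part 3 is the scaling limit of the spatial Moran model with interaction $\Gamma$ (Theorem 5).

### 1.2 Previous results

* Pathwise uniqueness holds when $\sigma$ is Hölder of order greater than $3/4$ (Mytnik and Perkins [16]), or equal to $3/4$ (Li, Xiong and Yang [12]).
* Uniqueness in law fails for $\sigma(z)=|z|^\gamma$ with $\gamma<3/4$ (Mueller, Mytnik and Perkins [14]; see also [4]).
* Duality gives uniqueness in law for $\sqrt z$ [10], for $\sqrt{z(1-z)}$ [17], for $z^\gamma$ with $1/2<\gamma<1$ (Mytnik [15]), and for certain power series (Athreya and Tribe [1]). For the exact Wright–Fisher coefficient it also handles irregular drifts [3, 11]. The case $z^\gamma$ with $\gamma<1/2$ was left open in [4, Remark 2].
* Han [8] proved uniqueness in law on the torus for Hölder coefficients bounded away from zero.
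* Li, Xiong and Yang [13] proved it for $\sqrt{zG(x,z)}$, with no drift and integrable initial data. There $G$ is bounded, continuous, strictly positive and locally Lipschitz in $x$.

Theorem 1 removes the Hölder assumption in the nondegenerate case and allows discontinuities. It also covers one-sided zeros of every order, two boundaries, asymmetric zeros and nonlinear drifts. Its conclusion cannot be improved to pathwise uniqueness [4, 20].

We do not treat the torus, $x$-dependent $\sigma$, measurable drifts or the borderline exponent $3/4$. Those aspects of the papers above are not contained in our results.

### 1.3 Method

We compare solutions in convex order. This idea is due to Cox, Fleischmann and Greven [5] for interacting diffusions; see [9] for Lipschitz SPDEs. Li, Xiong and Yang [13] compare arbitrary weak solutions through lattice backward equations and close the comparison by parabolic rescaling. We use both of these ideas. Differentiating a degenerate backward equation is classical in population genetics [7].

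Rescaling multiplies $\sigma^2$ by $\theta>1$. On its own it works only if a smooth function fits between $\sigma^2$ and $\theta\sigma^2$, which is false at a jump or for $z^\gamma$ with $\gamma<1/2$. Moreover, a nonlinear drift destroys the convexity on which the comparison rests. The new ingredients are the following.

* The comparison (Proposition 4.1) tolerates adapted drift errors in $L^1$, with a constant *independent of the noise coefficient*.
* We use this freedom to push a solution slightly in the direction in which $\sigma$ locally increases, and to add a small, strongly damped noise (Section 5). The damping computation, which produces the exponent $3/4$, is related to the one behind generalised couplings; see [8].
* A running cost restores convexity for smooth nonlinear drifts (Section 3), and an ordered coupling extends the result to all drifts satisfying (B) (Section 6).

## 2. Preliminaries and existence

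Let $p_t$ and $S_t$ be the kernel and semigroup of $\frac12\partial_x^2$. Consider the identities, for $f\in C_c^\infty(\mathbb R)$,

$$\langle u_t,f\rangle=\langle u_0,f\rangle+\int_0^t\big(\langle u_r,\tfrac12f''\rangle+\langle\beta_r,f\rangle\big)dr+\int_0^t\!\!\int f(y)\,\eta(r,y)\,W(dr,dy).\tag{2.1}$$

A *solution* of (1.1) is an adapted continuous $C_{\rm tem}$-valued process, on some filtered space with a white noise $W$, satisfying (2.1) with $\beta=b(x,u)$ and $\eta=\sigma(u)$.

Call a predictable field $\beta$ *tame* if

$$\sup_{t\le T,\,x\in\mathbb R}e^{-\lambda|x|}E|\beta(t,x)|^p<\infty\quad\text{for all }T,\lambda,p>0.$$

For $u_0\in C_{\rm tem}$ and tame $\beta,\eta$, the *Itô field with data* $(u_0,\beta,\eta)$ is

$$u(t,x)=S_tu_0(x)+\int_0^tS_{t-r}\beta_r(x)\,dr+\int_0^t\!\!\int p_{t-r}(x-y)\,\eta(r,y)\,W(dr,dy).\tag{2.2}$$

We use three standard facts; see Shiga [18, §§2 and 6], and [10] for the representation of the noise. The proofs of the first two use only growth bounds on the coefficients.

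**(F1)** For tame fields, (2.1) and (2.2) are equivalent. A solution of the martingale problem corresponding to (2.1) satisfies (2.1) for a white noise on an extended space. If a continuous $C_{\rm tem}$-valued process satisfies (2.1) with $|\beta|+|\eta|\le C|u|+\psi$ and $\psi$ tame, then $u$ is tame. Its bounds depend only on $C$, $u_0$ and the bounds for $\psi$. In particular, solutions of (1.1) are Itô fields.

**(F2)** An Itô field is tame and has a version in $C([0,\infty),C_{\rm tem})$. Itô fields with a common initial value and uniformly tame data are tight in this space.

**(F3)** Suppose random coefficients $\beta(t,x,z)$ and $\eta(t,x,z)$ are predictable, continuous in $(x,z)$, uniformly Lipschitz in $z$, and uniformly bounded at $z=0$. Then the equation with these coefficients has a unique solution on the given space. It is nonnegative if $u_0\ge0$, $\beta(t,x,0)\ge0$ and $\eta(t,x,0)=0$.

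The next lemma is needed only when $\sigma$ is discontinuous.

**Lemma 2.1.** *For an Itô field $u$ and $z\in\mathbb R$, we have $\eta=0$ almost everywhere on $\{u=z\}$, with respect to $dt\,dx\,dP$.*

*Proof.* Fix a compact rectangle $B\subset(0,\infty)\times\mathbb R$. For small $h$ write

$$u(t,x)=S_hu_{t-h}(x)+\eta(t-h,x)G_h(t,x)+e_h(t,x),$$

where $G_h=\int_{t-h}^t\int p_{t-r}(x-y)W(dr,dy)$. This variable is Gaussian with variance $\sqrt{h/\pi}$ and is independent of $\mathcal F_{t-h}$. By the Itô isometry, tameness and continuity of translations in $L^2$,

$$\int_BEe_h^2\le Ch^2+2\int_0^h\!\!\int p_r(y)^2\,\|\eta(\cdot-r,\cdot-y)-\eta(\cdot-h,\cdot)\|^2_{L^2(B\times\Omega)}\,dy\,dr=o(\sqrt h).$$

Conditioning on $\mathcal F_{t-h}$ gives, for $\varepsilon,\nu>0$,

$$P\big(u(t,x)=z,\ |\eta(t-h,x)|\ge\varepsilon\big)\le P(|e_h|>\nu h^{1/4})+C\nu/\varepsilon.$$

Integrate over $B$, let $h\to0$, and then let $\nu\to0$. Since $\eta(\cdot-h,\cdot)\to\eta$ in measure, the set $\{u=z,\ |\eta|>\varepsilon\}$ is null. ∎

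Let $\sigma_k\ge0$ be Borel functions of uniformly linear growth. We say that they *approximate* $\sigma$ if $z_k\to z$ implies $\liminf\sigma_k(z_k)\ge\sigma(z)$, and implies $\sigma_k(z_k)\to\sigma(z)$ when $\sigma$ is continuous at $z$. Under (S0), two examples are $\sigma+1/k$ and the Lipschitz functions

$$\sigma_k(z)=\inf_y\{\sigma(y)+k|z-y|\},\qquad\text{which increase pointwise to }\sigma.\tag{2.3}$$

**Lemma 2.2.** *Assume (S0), let $\sigma_k$ approximate $\sigma$, and let $b$ be continuous with linear growth. Let $u^k$ be Itô fields with uniformly tame data $(u_0,\beta^k,\eta^k)$. Suppose that for each $(t,x)$,*

$$\beta^k-b(x,u^k)\to0\quad\text{and}\quad\eta^k-\sigma_k(u^k)\to0\quad\text{in probability}.$$

*Then $(u^k)$ is tight and every limit point solves (1.1).*

*Proof.* Tightness is (F2). The primitives $\int_0^t\int_0^x\sigma_k(u^k)^2$ are also tight, since their local Lipschitz constants are controlled by local suprema of $|u^k|$. Pass to a subsequence and a Skorokhod representation. Almost surely, $u^k\to u$ locally uniformly, and $\sigma_k(u^k)^2$ converges weak-\* on compact sets to some $\bar a$.

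The moment bounds allow passage to the limit in the martingale identities, in the filtration generated by $u$ and the primitive of $\bar a$. By (F1), $u$ is an Itô field with data $(u_0,b(x,u),\sqrt{\bar a})$.

Since $\sigma_k$ approximate $\sigma$, we have $\bar a\ge\sigma(u)^2$ almost everywhere, with equality where $\sigma$ is continuous at $u$. On the remaining countably many level sets, Lemma 2.1 gives $\bar a=0$. So equality holds there too. ∎

**Existence under (B) and (S0).** Take $\sigma_k$ from (2.3). Let $b_k(x,\cdot)$ interpolate $b(x,\cdot)$ linearly on a finite grid in $[-k,k]$ of mesh at most $1/k$, and be constant outside $[-k,k]$. By (F3) the equation with coefficients $(b_k,\sigma_k)$ has a solution. By (F1) and Lemma 2.2, a subsequence converges to a solution of (1.1).

If $I$ is as in Theorem 1, include its finite endpoints in the grid. Since $0\le\sigma_k\le\sigma$, (F3) shows that the approximations stay in $I$. So does the limit.

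## 3. A formula with two lineages

Call $b$ *regular* if it has the following properties:

* it is continuous, and smooth in $z$;
* $b(x,0)$ and all $z$-derivatives of positive order are bounded;
* $\partial_z^2b=0$ outside a strip $\{|z|\le C\}$.

Primes on $b$ denote $z$-derivatives. Put $q(z)=\sqrt{1+z^2}$. For regular $b$, fix $K\ge0$ with

$$|b'|\le K,\qquad|b''(x,z)|\le Kq''(z).$$

Call $F(u)=G(\langle u,f_1\rangle,\dots,\langle u,f_d\rangle)$ *admissible* if:

* the $f_l$ are nonnegative, continuous and compactly supported;
* $G\ge0$ is smooth, with bounded derivatives of all positive orders;
* all second partial derivatives of $G$ are nonnegative.

Fix a regular $b$, an admissible $F$ and $T>0$. Let

$$w_R(x)=(e^{-|x|}-e^{|x|-2R})^+,$$

which increases to $e^{-|x|}$ as $R\to\infty$. Choose $R_0$ and $A$ with $\sum_l\|\partial_lG\|_\infty f_l\le Aw_{R_0}$. For $R\ge R_0$ define

$$\alpha(t)=Ae^{(2K+1)t},\qquad\Phi_R(u)=F(u_T)+K\int_0^T\alpha(T-t)\,\langle q(u_t),w_R\rangle\,dt.\tag{3.1}$$

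The second term is the running cost that will compensate for $b''$.

Let $\delta=R/n\le1$, $x_i=i\delta$, $w_i=w_R(x_i)$ and $\Lambda=\{i\in\mathbb Z:|i|<n\}$. Let

$$(\mathsf Dy)_i=\frac{y_{i+1}+y_{i-1}-2y_i}{2\delta^2}$$

be the generator of a simple random walk $\xi$ on $\mathbb Z$. For $y\in\mathbb R^\Lambda$ we compute $\mathsf Dy$ with $y_{\pm n}=0$, which corresponds to killing the walk when it leaves $\Lambda$. We use the standard bound

$$P_i(\xi_t=j)\le C\delta/\sqrt t.\tag{3.2}$$

Given $s\in C_c^\infty(\mathbb R)$ with $s\ge0$, put $c=s^2$. Consider the diffusion on $\mathbb R^\Lambda$

$$dY_i=\big((\mathsf DY)_i+b(x_i,Y_i)\big)dt+\delta^{-1/2}s(Y_i)\,dB_i,$$

where the $B_i$ are independent Brownian motions, and call its generator $\mathcal L$. Define $F^\delta(y)$ by replacing $\langle u,f_l\rangle$ with $\delta\sum_{i\in\Lambda}f_l(x_i)y_i$. Put $Q(y)=\delta\sum_{i\in\Lambda}w_iq(y_i)$ and

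$$V(t,y)=E_y\Big[F^\delta(Y_t)+K\int_0^t\alpha(t-r)Q(Y_r)\,dr\Big]\ge0.$$

All coefficients are smooth with bounded derivatives. By smooth dependence of SDEs on their initial data, $V$ is smooth in $y$, with bounded derivatives of every positive order for $t\le T$. It satisfies

$$\partial_tV=\mathcal LV+K\alpha(t)Q.\tag{3.3}$$

Write $V_i=\partial V/\partial y_i$ and $V_{ij}=\partial^2V/\partial y_i\partial y_j$.

**Lemma 3.1.** *For $t\le T$ and all $y,i,j$,*

$$|V_i(t,y)|\le\alpha(t)\,\delta w_i,\qquad0\le V_{ij}(t,y)\le C_s\delta^2.$$

*The constant $C_s$ may depend on $s$ but not on $\delta$. The first bound does not involve $s$.*

*Proof. First derivatives.* Write $b_i'=b'(x_i,y_i)$. Differentiating (3.3) and using the symmetry of $\mathsf D$ gives

$$\partial_tV_i=\Big(\mathcal L+\frac{c'(y_i)}{2\delta}\partial_i\Big)V_i+(\mathsf DV_\cdot)_i+b_i'V_i+K\alpha(t)\,\delta w_i\,q'(y_i).$$

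The first two terms form the generator of a Markov process. In it, a killed walk $\xi$ moves autonomously, and $Y$ receives the extra drift $c'(Y_\xi)/(2\delta)$ at the site $\xi$.

For $i\ne0$ we have $(\mathsf Dw)_i=\delta^{-2}(\cosh\delta-1)w_i\le w_i$, and $(\mathsf Dw)_0\le0$. Hence the killed walk satisfies $E_iw_{\xi_r}\le e^rw_i$. Since $|\partial_iF^\delta|\le A\delta w_i$ and $|q'|\le1$, the Feynman–Kac formula gives

$$|V_i|\le\delta w_i\Big(Ae^{(K+1)t}+K\int_0^te^{(K+1)r}\alpha(t-r)\,dr\Big)=\alpha(t)\,\delta w_i.$$

*Second derivatives.* Differentiating again gives

$$\begin{aligned}\partial_tV_{ij}={}&\Big(\mathcal L+\frac{c'(y_i)}{2\delta}\partial_i+\frac{c'(y_j)}{2\delta}\partial_j\Big)V_{ij}+(\mathsf DV_{\cdot j})_i+(\mathsf DV_{i\cdot})_j\\&+\Big(b_i'+b_j'+1_{\{i=j\}}\frac{c''(y_i)}{2\delta}\Big)V_{ij}+1_{\{i=j\}}H_i,\end{aligned}$$

where

$$H_i(t,y)=b''(x_i,y_i)V_i+K\alpha(t)\,\delta w_i\,q''(y_i).$$

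By the first bound and the choice of $K$, we have $0\le H_i\le2K\alpha(T)\delta$.

Now take two independent walks $\xi,\xi'$, started at $i$ and $j$, each adding its extra drift to $Y$. The Feynman–Kac formula gives

$$V_{ij}(t,y)=E\Big[\mathcal E_t\,\partial_{\xi_t}\partial_{\xi_t'}F^\delta(Y_t)+\int_0^t\mathcal E_r1_{\{\xi_r=\xi_r'\}}H_{\xi_r}(t-r,Y_r)\,dr\Big].\tag{3.4}$$

Here $\mathcal E_r$ is the exponential of the integrated zeroth-order coefficient, set to zero once either walk is killed. Every term in (3.4) is nonnegative, so $V_{ij}\ge0$.

Let $\ell_t=\delta^{-1}\int_0^t1_{\{\xi_r=\xi_r'\}}dr$, computed for the unkilled walks. Since $\partial_i\partial_jF^\delta\le C\delta^2$, formula (3.4) gives

$$V_{ij}\le C\delta^2\,E\big[(1+\ell_T)\,e^{\|c''\|_\infty\ell_T/2}\big].$$

By (3.2), $\sup_{i,j}E\ell_h\le C\sqrt h$ uniformly in $\delta$. Khas'minskii's lemma and the Markov property then bound every exponential moment of $\ell_T$ uniformly in $\delta$. ∎

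Formula (3.4) takes the place of a moment dual. It needs only two lineages, whatever the interaction, and no sign condition on the derivatives of the variance $c$.

## 4. Comparison of Itô fields

Keep $b,F,T,R$ as above, and write $\mathcal Q=[0,T]\times[-R,R]$. For an Itô field $u$ with drift $\beta$, define

$$\operatorname{Err}(u)=E\int_{\mathcal Q}|\beta-b(x,u)|\,dx\,dt+e^{-R}E\int_0^T\big(|u(t,R)|+|u(t,-R)|\big)dt.$$

**Proposition 4.1.** *Let $u$ and $v$ be Itô fields with noise coefficients $\eta$ and $\tilde\eta$, possibly on different spaces, and let $M>0$. Suppose some nonnegative $s\in C_c^\infty(\mathbb R)$ satisfies, almost everywhere on $\mathcal Q$ and almost surely,*

$$|\eta|\le s(u)\ \text{ where }|u|\le M,\qquad\text{and}\qquad|\tilde\eta|\ge s(v).$$

*Then*

$$E\big[\Phi_R(u);\ \sup_{\mathcal Q}|u|<M\big]\le E\Phi_R(v)+\alpha(T)\Big(\int_{-R}^R|u_0-v_0|\,dx+\operatorname{Err}(u)+\operatorname{Err}(v)\Big).\tag{4.1}$$

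The function $s$ does not appear in (4.1).

*Proof. Step 1: lattice projection.* Let $J_i=[x_i-\delta/2,x_i+\delta/2)$. For $x\in J_i$ and $y\in J_j$, put $p_t^\delta(x,y)=\delta^{-1}P_i(\xi_t=j)$, using the unkilled walk. Define $U^\delta$ by (2.2), with the same data as $u$ but with $p^\delta$ in place of $p$. Its value $U_i$ on $J_i$ satisfies

$$dU_i=(\mathsf DU)_i\,dt+\Big(\delta^{-1}\int_{J_i}\beta\,dx\Big)dt+\delta^{-1}\int_{J_i}\eta\,W(dt,dx),\qquad i\in\mathbb Z.$$

For $t\le T$ we have $p^\delta_t\le Ct^{-1/2}$ and $\int p^\delta_t(x,y)e^{|y-x|}dy\le C$. The local central limit theorem and uniform integrability therefore show that

$$d_\delta(t,x):=\int|p^\delta_t(x,y)-p_t(x-y)|\,e^{|y|/2}dy\longrightarrow0\qquad(t>0),$$

boundedly on $\mathcal Q$. By tameness and the Itô isometry,

$$E|U^\delta(t,x)-u(t,x)|^2\le Cd_\delta(t,x)+C\int_0^tr^{-1/2}d_\delta(r,x)\,dr.$$

Thus $U^\delta(t,x)\to u(t,x)$ in $L^2(P)$, pointwise and boundedly on $\mathcal Q$. At $t=0$ this holds by continuity of $u_0$.

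*Step 2: Itô's formula.* Let $U_\Lambda=(U_i)_{i\in\Lambda}$ and

$$Z_t=V(T-t,U_\Lambda(t))+K\int_0^t\alpha(T-r)Q(U_\Lambda(r))\,dr\ge0.$$

By Step 1, $Z_T\to\Phi_R(u)$ in $L^1$. By (3.3), $Z$ is a martingale plus $\int_0^t(D_1+D_2+D_3)\,dr$, where

$$\begin{aligned}D_1&=\sum_{i\in\Lambda}\frac{V_i}\delta\int_{J_i}\big(\beta-b(x_i,U_i)\big)dx,\\D_2&=\frac{V_{n-1}U_n+V_{1-n}U_{-n}}{2\delta^2},\\D_3&=\sum_{i\in\Lambda}\frac{V_{ii}}{2\delta^2}\int_{J_i}\big(\eta^2-c(U_i)\big)dx.\end{aligned}$$

We have $w_i\le1$ and $w_{\pm(n-1)}=2e^{-R}\sinh\delta$. So Step 1 and the first bound of Lemma 3.1 give

$$\limsup_{\delta\to0}E\int_0^T(|D_1|+|D_2|)\,dt\le\alpha(T)\operatorname{Err}(u).$$

Let $\tau=T\wedge\inf\{t:\max_{|x|\le R}|u(t,x)|\ge M\}$. Before $\tau$ we have $\eta^2\le c(u)$ on $[-R,R]$. The second bound of Lemma 3.1 then gives

$$D_3\le C_s\int_{-R}^R|c(u)-c(U^\delta)|\,dx.$$

The expected time integral of the right side tends to zero. Since $Z_\tau\ge0$, and $\tau=T$ on $\{\sup_{\mathcal Q}|u|<M\}$, we obtain

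$$E\big[\Phi_R(u);\ \sup_{\mathcal Q}|u|<M\big]\le V(T,U_\Lambda(0))+\alpha(T)\operatorname{Err}(u)+o(1).$$

*Step 3.* Apply the same computation, without stopping, to the projection $\tilde U^\delta$ of $v$. Now $D_3\ge-C_s\int_{-R}^R|c(v)-c(\tilde U^\delta)|\,dx$, so

$$V(T,\tilde U_\Lambda(0))\le E\Phi_R(v)+\alpha(T)\operatorname{Err}(v)+o(1).$$

By Lemma 3.1 the two values of $V$ differ by at most $\alpha(T)\int_{-R}^R|u_0-v_0|\,dx$. Let $\delta\to0$. ∎

## 5. Uniqueness for regular drifts

Assume (S0) and (S1). Given two solutions, we perturb the second so that a smooth function separates its noise coefficient from that of the first. The next lemma supplies the direction $\zeta$ of the perturbation.

**Lemma 5.1.** *Fix $M>0$ and $\vartheta\in(1,2]$, and put $L_M=2L(M+2)+1$. There exist $\gamma\in(3/4,1]$, $\rho>0$ and $\zeta\in C_c^\infty(\mathbb R;[-1,1])$ with the following property. For all small $\varepsilon>0$ there is $s\in C_c^\infty(\mathbb R)$ with $0\le s\le L_M$ such that:*

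1. *$\sigma\le s$ on $[-M,M]$;*
2. *$s(z)\le\vartheta^2\sigma(z')+5\varepsilon^\gamma$ whenever $|y-z|\le\rho$ and $|z'-z-\varepsilon\zeta(y)|\le\varepsilon/4$.*

*Proof.* Consider open intervals of length at most $1$. Call one *rising* if (1.2) holds for all $z\le z'$ in it, with some exponent above $3/4$. Call it *falling* if the same holds for all $z\ge z'$.

Let $C_+$ be the set of points of $[-M,M]$ lying in no falling interval, and $C_-$ the set of those lying in no rising interval. These sets are compact, and they are disjoint by (S1). Choose $\rho$ and $\zeta$ so that $\zeta=\pm1$ within distance $2\rho$ of $C_\pm$.

Cover $[-M,M]$ by finitely many open intervals $O_l$, with centres $o_l\in[-M,M]$ and radii $\rho_l\le\rho$. Choose them so that the concentric interval of radius $3\rho_l$ is rising if $o_l\in C_+$, falling if $o_l\in C_-$, and both otherwise. Let $\gamma\in(3/4,1]$ be an exponent valid for all of them, and take $\varepsilon<\min_l\rho_l$.

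For $z_0\in[-M,M]$, choose $O_l\ni z_0$ and put

$$z_1=z_0+\tfrac\varepsilon2\zeta(o_l),\qquad k(z_0)=\vartheta\sigma(z_1)+\varepsilon^\gamma,\qquad N(z_0)=O_l\cap(z_0-\tfrac\varepsilon4,z_0+\tfrac\varepsilon4).$$

Let $z\in N(z_0)$, and let $y,z'$ be as in part 2. The points $z,z_1,z'$ lie in the tripled interval, with $|z-z_1|\le\varepsilon$ and $|z_1-z'|\le2\varepsilon$. If $o_l\in C_+$, then $\zeta(y)=1$ and $z\le z_1\le z'$. If $o_l\in C_-$, then $\zeta(y)=-1$ and $z\ge z_1\ge z'$. Otherwise the order does not matter. In every case two applications of (1.2) give

$$\sigma(z)\le k(z_0)\le\vartheta^2\sigma(z')+5\varepsilon^\gamma.$$

Also $k(z_0)\le L_M$. Take finitely many smooth functions $\chi_m\ge0$, each supported in some $N(z^{(m)})$, with $\sum\chi_m\le1$ and equality on $[-M,M]$. Then $s=\sum_mk(z^{(m)})\chi_m$ has the required properties. ∎

**Proposition 5.2.** *If $b$ is regular, solutions of (1.1) are unique in law.*

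*Proof.* Let $u$ and $u'$ be solutions with the same initial value. Fix $F,T,R,M$ and $\vartheta\in(1,2]$, and take $\gamma,\rho,\zeta$ from Lemma 5.1.

*Step 1: rescaling.* Put $\theta=\vartheta^4$ and $\tilde u(t,x)=u'(\theta^2t,\theta x)$. A change of variables in (2.2) shows that $\tilde u$ is an Itô field with respect to a white noise $\tilde W$. Its drift is $\theta^2b(\theta x,\tilde u)$ and its noise coefficient is $\theta^{1/2}\sigma(\tilde u)=\vartheta^2\sigma(\tilde u)$.

*Step 2: an adapted shift.* Extend $\tilde u$ to negative times by its initial value. Let $\bar u$ be its convolution with a smooth probability density supported in $(0,h)\times(-h,h)$. Then $\bar u$ is smooth and adapted, and its derivatives are tame. As $h\to0$, it converges to $\tilde u$ uniformly on $\mathcal Q$, almost surely.

Put $\phi=\zeta(\bar u)$. This is an Itô field with no noise and with tame drift $(\partial_t-\frac12\partial_x^2)\phi$.

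*Step 3: a damped noise.* Let $X=5\varepsilon^\gamma X^\circ$, where

$$X^\circ(t,x)=\int_0^t\!\!\int e^{-(t-r)/\varepsilon}p_{t-r}(x-y)\,\tilde W(dr,dy).$$

Then $X$ is an Itô field with data $(0,-X/\varepsilon,5\varepsilon^\gamma)$. The spatial Fourier modes of $X^\circ$ are Ornstein–Uhlenbeck processes with rates $\varepsilon^{-1}+\omega^2/2$. Hence, uniformly in $\varepsilon$,

$$EX^\circ(t,x)^2\le C\varepsilon^{1/2},\qquad E|X^\circ(t,x)-X^\circ(t',x')|^2\le Cd,$$

where $d=|t-t'|^{1/2}+|x-x'|$. So for $\nu\in(0,1)$ the increments have variance at most $C\varepsilon^{(1-\nu)/2}d^\nu$.

The field $X^\circ$ is Gaussian and vanishes at $t=0$. Kolmogorov's criterion therefore gives $E\sup_{\mathcal Q}|X^\circ|\le C_\nu\varepsilon^{(1-\nu)/4}$. Since $\gamma>3/4$, a small $\nu$ yields

$$\varepsilon^{-1}E\sup_{\mathcal Q}|X|\longrightarrow0\qquad(\varepsilon\to0).\tag{5.1}$$

*Step 4: the competitor.* Let $\tau$ be the first time at which

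$$\max_{|x|\le R}|\bar u-\tilde u|\ge\rho/2\quad\text{or}\quad\max_{|x|\le R}|X|\ge\varepsilon/4.$$

By Step 2 and (5.1), $\lim_{h\to0}\limsup_{\varepsilon\to0}P(\tau\le T)=0$.

Let $X'$ be the Itô field driven by $\tilde W$ with data $(0,0,L_M1_{\{t>\tau\}})$. It vanishes up to time $\tau$, and $EX'(t,x)^2\le CL_M^2P(\tau\le T)$ on $\mathcal Q$. Define

$$v=\tilde u-\varepsilon\phi+X+X'.$$

This Itô field has noise coefficient

$$\tilde\eta=\vartheta^2\sigma(\tilde u)+5\varepsilon^\gamma+L_M1_{\{t>\tau\}}.$$

Take $\varepsilon$ small and $s$ from Lemma 5.1. We claim that $\tilde\eta\ge s(v)$ almost everywhere on $\mathcal Q$. For $t>\tau$ this holds because $s\le L_M$. For $t<\tau$ we have

$$|\bar u-v|\le\tfrac\rho2+\tfrac{5\varepsilon}4\le\rho,\qquad|\tilde u-v-\varepsilon\zeta(\bar u)|=|X|\le\tfrac\varepsilon4.$$

So part 2 of Lemma 5.1 applies with $(z,z',y)=(v,\tilde u,\bar u)$. Together with part 1, this shows that (4.1) holds for $u$ and $v$.

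*Step 5: limits.* The functions $F$, $q$ and $b(x,\cdot)$ are Lipschitz. Hence the right side of (4.1) is Lipschitz in $v$ and its drift, for the norm $\|\cdot\|=\sup_{\mathcal Q}E|\cdot|$. We have

$$\|v-\tilde u\|\le\varepsilon+\|X\|+CL_MP(\tau\le T)^{1/2}.$$

The drifts of $v$ and $\tilde u$ differ in this norm by at most $C_h\varepsilon+\|X\|/\varepsilon$. Let $\varepsilon\to0$ and then $h\to0$. By (5.1), inequality (4.1) holds with $\tilde u$ in place of $v$.

Next let $\vartheta\downarrow1$. By continuity of $u'$ and $b$, and uniform integrability, (4.1) holds with $u'$ in place of $v$.

For the solutions $u$ and $u'$, only the boundary term of $\operatorname{Err}$ is present, and it is $O(e^{-R/2})$ by tameness. Let $M\to\infty$ and then $R\to\infty$. Monotone convergence gives

$$E\Phi_\infty(u)\le E\Phi_\infty(u')<\infty,$$

where $\Phi_\infty$ is (3.1) with weight $e^{-|x|}$. By symmetry, equality holds.

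*Step 6: identifying the law.* Given $G_0\in C_c^\infty(\mathbb R^d)$, put $G_1(y)=Nq(y_1+\dots+y_d)$. For large $N$, both $G_1$ and $G_0+G_1$ define admissible functionals. Use the same $A$ and $R_0$ for both and subtract the two equalities. The running costs cancel, so $G_0(\langle u_T,f_1\rangle,\dots,\langle u_T,f_d\rangle)$ has the same expectation for $u$ and $u'$.

Thus the one-time marginals are unique for every $T$ and every $u_0\in C_{\rm tem}$. Conditionally on its past at a fixed time, a solution almost surely solves the same martingale problem from its current value. The usual induction on the number of time points [19, §6.2] gives uniqueness of all finite-dimensional distributions. ∎

## 6. General drifts: end of the proof of Theorem 1

Assume (B). We first construct regular majorants of $b$. The function $g(x,z)=b(x,z)-Lz$ is nonincreasing in $z$, and $|g|\le2L(1+|z|)$. Let $\chi_j$ be continuous and nonincreasing, equal to $1$ on $(-\infty,-j-1]$ and to $0$ on $[-j,\infty)$. Put

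$$g_j(x,z)=(1-\chi_j(z))\,g(x,z\wedge j)+2L(1-z)\chi_j(z).$$

Then $g_j\ge g$, and $g_j$ is nonincreasing in $z$. With a smooth probability density $\mu_j$ supported in $[0,1/j]$, define

$$b_j(x,z)=Lz+\int g_j(x,z-y)\,\mu_j(y)\,dy.$$

Each $b_j$ is regular, $b_j\ge b$, and $b_j-Lz$ is nonincreasing in $z$. Moreover $b_j\to b$ pointwise, and $|b_j|\le C(1+|z|)$ uniformly in $j$. Let $P_j$ be the unique law of the solution with coefficients $(b_j,\sigma)$ and initial value $u_0$.

Let $u$ be any solution with coefficients $(b,\sigma)$ and initial value $u_0$. Put $e_j=(b_j-b)(x,u)\ge0$ and take $\sigma_k$ from (2.3). By (F3), on the same probability space there is a solution $\psi\ge0$ of

$$\partial_t\psi=\tfrac12\partial_x^2\psi+b_j(x,u+\psi)-b_j(x,u)+(e_j\wedge k)+\big(\sigma_k(u+\psi)-\sigma_k(u)\big)\dot W,\qquad\psi_0=0.$$

Its drift is at most $L\psi+e_j$. Taking expectations in (2.2) and iterating gives

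$$E\psi(t,x)\le\epsilon_j(t,x):=e^{Lt}\int_0^tS_{t-r}\big(Ee_j(r,\cdot)\big)(x)\,dr.$$

This bound does not depend on $k$. By dominated convergence, it tends to zero as $j\to\infty$.

The field $v^k=u+\psi$ has drift and noise coefficient

$$b_j(x,v^k)-(e_j-k)^+\qquad\text{and}\qquad\sigma_k(v^k)+(\sigma-\sigma_k)(u).$$

Both are bounded by $C(1+|u|+|v^k|)$, so they are tame uniformly in $k$ by (F1). By Lemma 2.2 and Proposition 5.2, the law of $v^k$ converges to $P_j$ as $k\to\infty$.

Let $H$ be a bounded Lipschitz function of the values at finitely many points $(t_l,x_l)$. Then

$$\Big|EH(u)-\int H\,dP_j\Big|\le C_H\sum_l\epsilon_j(t_l,x_l)\longrightarrow0.$$

The laws $P_j$ do not depend on the choice of $u$, so the law of $u$ is unique. Together with Section 2, this proves Theorem 1. ∎

## 7. Proof of Theorem 2

We may take $z_0=0$. After increasing $\gamma$ slightly, keeping $\gamma<3/4$, we may assume $\sigma(z)\ge|z|^\gamma$ on $[-2\rho,2\rho]$ for some $\rho>0$.

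We use the main theorem of [14]. It states that $\partial_tu^\circ=\frac12\partial_x^2u^\circ+|u^\circ|^\gamma\dot W$, with $u^\circ_0=0$, has a solution that is not identically zero with positive probability. Its paths are continuous in the space of rapidly decreasing continuous functions, and hence in the supremum norm.

Let $\tau$ be the first time $\|u^\circ_t\|_\infty$ reaches $\rho$. Let $u$ be the Itô field with data $(0,0,\eta)$, where $\eta=|u^\circ|^\gamma1_{\{t\le\tau\}}$. Then $u=u^\circ$ up to time $\tau$, so

$$\eta\le|u|^\gamma1_{\{|u|\le\rho\}}.$$

Also $\eta$ is not almost everywhere zero. Fix a nonzero $f\ge0$ in $C_c(\mathbb R)$. For $T$ large enough, $\langle u_T,f\rangle$ has mean zero and positive variance. The admissible functional $F=q(\langle\cdot,f\rangle)$ therefore satisfies $EF(u_T)>1$.

By Section 2 there is a solution $v^k$ started from $0$ with no drift and noise coefficient $\sigma+1/k$. There is $s\in C_c^\infty(\mathbb R)$ with

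$$|z|^\gamma1_{\{|z|\le\rho\}}\le s(z)\le\sigma(z)+1/k.$$

Apply Proposition 4.1 with $b=0$ and $K=0$. Letting $M\to\infty$ and then $R\to\infty$ gives $EF(v^k_T)\ge EF(u_T)$.

By Lemma 2.2 and uniform integrability, a limit point $v$ of $(v^k)$ solves (1.1) and has $EF(v_T)>1$. The zero solution has $F=1$, so the two laws differ. ∎

## 8. The spatial Moran model with interactive neutral reproduction

Place a deme of $N$ individuals at each point $x_i=i\delta$, $i\in\mathbb Z$. Let $Y_i$ be its proportion of unfit individuals. Let $\Gamma$ be as in Corollary 4(3), and put $a(z)=z(1-z)\Gamma(z)$. Let $b_\pm\ge0$ be Lipschitz on $[0,1]$, with $b_+(1)=b_-(0)=0$. The transitions are:

* $Y_i\to Y_i\pm1/N$ at rate $\dfrac{N^2}{2\delta}a(Y_i)+Nb_\pm(Y_i)$;
* each pair of neighbouring demes swaps one uniformly chosen individual from each, at rate $N/(2\delta^2)$.

With $\Gamma(z)=r+\kappa(1-z)$, each deme follows the Moran model of [2]. The mutation and selection terms of that model give Lipschitz functions $b_\pm$. Any acceptance rule based on finitely many checking individuals gives a polynomial $\Gamma$ that is nonnegative on $[0,1]$, so it is covered too.

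Let $u^{\delta,N}(t,x)=Y_i(t)$ for $x\in J_i$. Let $\mathcal B$ be the compact metrisable space of measurable functions $\mathbb R\to[0,1]$ with the weak-\* topology.

**Theorem 5.** *Let $\delta\to0$ and $N\to\infty$, at any relative speed. Suppose the initial states are deterministic and $\sup_i|Y_i(0)-u_0(x_i)|\to0$ for a continuous $u_0:\mathbb R\to[0,1]$. Then $u^{\delta,N}$ converges in law in $D([0,\infty),\mathcal B)$ to the unique solution of*

$$\partial_tu=\tfrac12\partial_x^2u+(b_+-b_-)(u)+\sqrt{u(1-u)\Gamma(u)}\,\dot W.$$

*Proof.* Put $b=b_+-b_-$. For $f\in C_c^\infty(\mathbb R)$, write $f_i=f(x_i)$. The process $\delta\sum_if_iY_i$ has drift

$$\delta\sum_i\big((\mathsf Df)_iY_i+f_ib(Y_i)\big).$$

Its martingale part has jumps of size $O(\delta/N)$ and predictable quadratic variation with density $\delta\sum_if_i^2a(Y_i)+O(\delta/N)$. These characteristics are uniformly bounded. So $u^{\delta,N}$ is tight, and its limit points are continuous in $\mathcal B$.

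To pass to the limit in the nonlinear terms, we estimate spatial increments. For $i\ne j$, let $\pi_t(l)=P_i(\xi_t=l)-P_j(\xi_t=l)$. If $M_l$ is the martingale part of $Y_l$, then

$$Y_i(t)-Y_j(t)=\sum_l\pi_t(l)Y_l(0)+\int_0^t\sum_l\pi_{t-r}(l)\big(b(Y_l(r))\,dr+dM_l(r)\big).$$

Let $\nabla$ denote the nearest-neighbour difference. Parseval's identity, and the relation $\frac d{dt}\|\pi_t\|_2^2=-\delta^{-2}\|\nabla\pi_t\|_2^2$, give

$$\int_0^\infty\|\pi_t\|_2^2\,dt=\delta|x_i-x_j|,\qquad\delta^{-2}\int_0^\infty\|\nabla\pi_t\|_2^2\,dt=2.$$

The first identity controls the transitions within demes, and the second controls the swaps. Hence the martingale term has variance at most $C|x_i-x_j|+1/N$.

By (3.2) and unimodality of the walk, $\|\pi_t\|_1\le C|x_i-x_j|/\sqrt t$. So the drift term is at most $C_T|x_i-x_j|$ for $t\le T$.

The initial term is at most $E_0|u_0(x_i+\delta\xi_t)-u_0(x_j+\delta\xi_t)|+o(1)$. By continuity of $u_0$ and tightness of $\delta\xi_t$, this is small with $|x_i-x_j|$, locally uniformly.

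Therefore, for a spatial mollifier $\mu_h$ supported in $[-h,h]$ and all $T,R$,

$$\lim_{h\to0}\ \limsup_{\delta,N}\ E\int_0^T\!\!\int_{-R}^R\big|u^{\delta,N}-\mu_h*u^{\delta,N}\big|\,dx\,dt=0.$$

We may thus replace $u^{\delta,N}$ by $\mu_h*u^{\delta,N}$ inside $a$ and $b$. The resulting functionals are continuous on $\mathcal B$. Pass to the limit, and then let $h\to0$. Every limit point solves the martingale problem for the stated equation.

By (F1) and (F2), such a limit has a jointly continuous version, which is a solution. Theorem 1 identifies its law. ∎
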